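\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}\newcommand{\Ga}{\Gamma}\newcommand{\La}{\Lambda}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}\newcommand{\wh}{\widehat}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fd}{\mathfrak d}
\newcommand{\bp}{\mathbf p}\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Kos}{Kos}\DeclareMathOperator{\vol}{vol}
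\newtheorem*{thm*}{Theorem}\newtheorem*{prop*}{Proposition}\newtheorem*{lem*}{Lemma}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}\newtheorem*{defn*}{Definition}
\theoremstyle{remark}\newtheorem*{rems*}{Remarks}

\title{Fusion at large primes and the global plectic conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the plectic conjecture of Nekov\'a\v{r}--Scholl for a large class of compact adjoint Shimura varieties of types $A$, $B$, $C$ and $D$, in every degree and with no hypothesis on residual Galois representations. For example, it holds for all compact Shimura varieties of odd special orthogonal groups over a totally real field $F$, provided that some prime away from $\ell$ and the level is totally ramified in $F$. We obtain the transpositions in the plectic Galois group from limits of fusion operators, taken along primes whose Frobenius elements approach an element of inertia.
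\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a totally real field of degree $d$, and let $(G,X)$ be a Shimura datum with $G=\mathrm{R}_{F/\bQ}H$. The Galois representations expected in the cohomology of $\Sh_K(G,X)$ are tensor products, with one factor for each real place of $F$. This led Nekov\'a\v{r}--Scholl to introduce the group $\Ga^{\mathrm{plec}}=\mathrm{Aut}_F(F\otimes_\bQ\overline\bQ)\cong\Ga_F^d\rtimes\mathfrak S_d$. The stabilizer $\Ga^{[\mu]}\subseteq\Ga^{\mathrm{plec}}$ of the Hodge cocharacter $\mu$ contains the Galois group $\Ga_E$ of the reflex field.

\begin{conj*}[{\cite[Conjecture 6.1]{NS16}}]
Suppose that $\Sh_K(G,X)$ is compact, and let $\xi$ be an algebraic representation of $G$ over $\Ql$. Then the object $R\Ga(\Sh_K(G,X)_{\overline\bQ},\xi)$ of $D^b(\Ga_E,\Ql)$ has a canonical lift to $D^b(\Ga^{[\mu]},\Ql)$.
\end{conj*}

Li-Huerta used fusion to prove the analogs for function fields \cite{LH21} and for local Shimura varieties \cite{LH22}. Daniels--van Hoften--Kim--Zhang \cite{DHKZ} treated decomposition groups at primes that split completely in $F$, extending the partial Frobenii of Nekov\'a\v{r} \cite{Nek18} and Lee \cite{Lee22}. The published results for the global group concern forms of $\GL_2$. There, Nekov\'a\v{r}'s semisimplicity theorem gives a noncanonical action on cohomology \cite{Nek18,DS20}, and Jiang--Pan \cite{JP26} construct an action on the locally analytic completed cohomology of Hilbert modular varieties, localized at suitable strongly irreducible Galois representations. In this paper we construct the global action for groups of arbitrary rank.

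Throughout, $H$ is adjoint, absolutely simple and anisotropic, and $(G,X)$ is of abelian type. Let $F'$ be the smallest extension of $F$ over which $H$ is an inner form of a split group. Write $\mu=(\mu_\tau)$, where $\tau$ runs over embeddings $F\to\overline\bQ$. We assume that
\begin{equation}\tag{H}
F'=F,\quad\text{or $F'$ is a CM field and no nontrivial $\mu_\tau$ is conjugate to $\mu_\tau^{-1}$.}
\end{equation}
The first alternative is automatic in types $A_1$, $B$ and $C$. The second covers unitary groups with no place of signature $(a,a)$. Fix $K$, and let $S$ be a finite set of primes containing $\ell$ such that, above every prime outside $S$, the group $H$ is unramified and $K$ is a product of hyperspecial subgroups.

\begin{thmA}
Suppose that $F'=F$ and that one of the following holds.
\begin{enumerate}[\upshape a)]
\item Some prime outside $S$ is totally ramified in $F$.
\item Some prime outside $S$ ramifies in $F$, and $\Ga_\bQ$ is $2$-transitive on $\Hom(F,\overline\bQ)$.
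\item No prime in $S$ ramifies in $F$, and at least $d-1$ of the $\mu_\tau$ are nontrivial and Galois conjugate to each other.
\item The Galois closure of $F$ has group $\mathfrak S_d$.
\end{enumerate}
Then the plectic conjecture holds for $\Sh_K(G,X)$ and every $\xi$.
\end{thmA}

In types $B$ and $C$, the condition on $\mu$ in c) says that $H$ is compact at no more than one real place. Conditions a), b) and d) allow any signature.

Theorem A is a special case of the following result. The \emph{legs} of $(G,X)$ are the pairs $x=(\tau,\mu_\tau)$ with $\mu_\tau\neq1$, and $\Sigma$ denotes the set of legs. We say that two legs $x$ and $x'$ are \emph{linked} if $x'=\iota x$ for some $\iota\in\Ga_\bQ$ that lies in an inertia group at a prime outside $S$. Let $\Ga^\flat\subseteq\Ga^{[\mu]}$ be the preimage of the group of permutations of $\Sigma$ generated by $\Ga_E$ and by the transpositions of linked legs.

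\begin{thmB}
The action of $\Ga_E$ on $H^*(\Sh_K(G,X)_{\overline\bQ},\xi)$ extends canonically to a continuous action of $\Ga^\flat$ that commutes with Hecke operators, and $R\Ga(\Sh_K(G,X)_{\overline\bQ},\xi)$ lifts canonically to $D^b(\Ga^\flat,\Ql)$. If $\ell$ exceeds a constant depending only on $\dim G$, then $\Ga^\flat$ also acts on integral, torsion and completed cohomology at neat level.
\end{thmB}

The next theorem gives a precise meaning to ``canonically.'' In \ref{ss:natural} we define a profinite ring $\cE$ of \emph{natural operators}, which are compatible endomorphisms of the integral cohomology complexes at all levels. We call an automorphic representation $\pi$ \emph{big} if it has generic weight and is Steinberg above $\ell$. For big $\pi$, the $\pi$-part $V(\pi)$ of cohomology is a multiple of the expected tensor product $R(\pi)$, and $R(\pi)$ is irreducible. Hence $\Ga^{[\mu]}$ acts on $V(\pi)$.

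\begin{thmC}
A natural operator that kills $V(\pi)$ for every big $\pi$ is killed by a power of the order of the Weyl group of $G$.
\end{thmC}

The action in Theorem B is the unique action by elements of $\cE[\frac1\ell]$ that induces the evident action on each $V(\pi)$.

\begin{rems*}\hfill
\begin{enumerate}[(1)]
\item Nothing is localized. The theorems include endoscopic classes, nontempered classes, and classes outside the middle degree.
\item Let $H$ be unitary with $F'=FF_0$, where $F_0$ is imaginary quadratic and unramified outside $S$. If all legs have the same signature relative to $F_0$, then conditions a) and c) still give $\Ga^\flat=\Ga^{[\mu]}$, by the proof in \ref{ss:proofA}.
\item We do not prove the conjecture in full. Besides our assumptions on $H$, we need enough linked legs. With integral coefficients we obtain an action on cohomology groups, and we do not construct a lift to the derived category of $\Ga^\flat$.
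\end{enumerate}
\end{rems*}

Let us describe the proof of Theorem B. By Theorem C, it is enough to show that generators of $\Ga^\flat$ act on the $V(\pi)$ through $\cE[\frac1\ell]$. Elements that move no leg are limits of partial Frobenii. The difficulty lies with transpositions. Suppose that the Frobenius $\phi$ at $p$ has two legs in the same cycle. Then fusion at $p$ produces operators that mix these legs, as in \cite{LH22}. However, we can identify their action on $V(\pi)$ only up to conjugation by the commutant of a power of $\phi$, and this commutant is large.

To remove the ambiguity, we let $p\to\infty$ and let $\phi$ approach $\iota\exp(\ell^mY)$, where $\iota$ links the two legs and $Y$ is an $\iota$-invariant element of the Lie algebra of the Galois group. Since $\iota$ has finite order in every relevant adjoint representation, the limiting operator commutes with $Y$. This still gives only one $Y$ on each $V(\pi)$. But there are two families of big representations whose Galois representations are independent, and each of which suffices for Theorem C. We may therefore take $Y=Y_0$ on the first family and $Y=Y_1$ on the second. By Theorem C, the limit commutes with both $Y_0$ and $Y_1$ everywhere, and this determines it. The transposition is then a polynomial in known operators, up to a denominator coming from an auxiliary prime.

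We remove this denominator by a Hartogs argument that uses many Taylor--Wiles primes at once. The same argument proves Theorem C. The idea of checking plectic identities on a dense set of forms of very general weight appears for Hilbert modular varieties in \cite{JP26}.

\subsection*{Outline}
In \S\ref{s:natural}, we define natural operators and recall the local operators supplied by Igusa stacks. In \S\ref{s:big}, we study big representations. In \S\ref{s:hartogs}, we prove Theorem C and a criterion for removing denominators. In \S\ref{s:limits}, we take limits of local operators. Finally, in \S\ref{s:proof} we prove Theorem B and Theorem A.

\section{Natural operators}\label{s:natural}
We begin by fixing notation. We then define the ring in which the plectic group will be constructed, and we recall the operators available at a single large prime.

\subsection{}\label{ss:notation}
Write $N$ for the complex dimension of $X$, and abbreviate $\Sh_K(G,X)_{\overline\bQ}$ to $\Sh_K$. Let $L$ be the Galois closure of $F'$ over $\bQ$, and put $e=[L:\bQ]$. Fix an isomorphism $\mathbb C\cong\Ql$. Let $\cO$ be the ring of integers in a finite extension of $\bQ_\ell$ that splits $G$ and contains a square root of every element of $\bZ_\ell^\times$. Put $\La_n=\cO/\ell^n$.

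An element of $\Ga^{\mathrm{plec}}$ is a family $(g_\tau)$ in $\Ga_\bQ$ such that $\tau\mapsto g_\tau\tau$ is bijective. It lies in $\Ga^{[\mu]}$ if $g_\tau\mu_\tau=\mu_{g_\tau\tau}$ for all $\tau$. For a leg $x=(\tau,\mu_\tau)$, write $\Ga_x$ for its stabilizer in $\Ga_\bQ$. For $g\in\Ga_x$, write $g_x\in\Ga^{[\mu]}$ for the family with entry $g$ at $\tau$ and $1$ elsewhere. By (H), the group $\Ga_x$ acts trivially on the Dynkin diagram at $\tau$.

The dual group $\wh G=\prod_\tau\wh H_\tau$ is simply connected. Write $\wh\fg=\bigoplus_\tau\wh\fh_\tau$ for its Lie algebra. Every Galois conjugate $x=(\tau,\nu)$ of a leg determines a minuscule representation $r_x$ of $\wh H_\tau$, and we put $r_\mu=\bigotimes_{x\in\Sigma}r_x$. Frobenius elements are geometric. We normalize $r_\mu$ and Satake parameters so that the congruence relation takes the form stated in \ref{ss:local}.

Fix a cocharacter $\eta=(\eta_\tau)$ of the maximal torus of $\wh G$ that separates the weights of every $r_x$. In type $D$, the $r_x$ are either all standard or all half-spin representations \cite[2.3]{Del79}. In the half-spin case, we take each $\eta_\tau$ to be fixed by the diagram involution.

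\subsection{}\label{ss:natural}
Let $S_0$ be the set of primes outside $S$ that ramify in $F$, and let $K_{S_0}$ be the component of our given level at $S_0$. From now on, a \emph{level} is a neat compact open subgroup of the form $K=K_{S_0}K^{S_0}$. Put $\mathbf G=G(\bA_f^{S_0})$. For levels $K'\lhd K$, write $C_n(K',K)$ for $R\Ga(\Sh_{K'},\La_n)$, viewed as an object of $D(\La_n[K/K'])$. A triangulation of $\Sh_K(\mathbb C)$ represents it by a complex of finite free modules in degrees $[0,2N]$.

\begin{defn*}
A \emph{natural operator} is a family of endomorphisms of the $C_n(K',K)$ that is compatible with
\begin{enumerate}[i)]
\item extension of scalars along $\La_{n+1}\to\La_n$,
\item extension of scalars along $\La_n[K/K'']\to\La_n[K/K']$ for $K''\subseteq K'$,
\item restriction to subgroups of $K/K'$,
\item conjugation by elements of $\mathbf G$.
\end{enumerate}
Write $\cE$ for the $\cO$-algebra of natural operators.
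\end{defn*}

Each $C_n(K',K)$ has finitely many endomorphisms, so $\cE$ is profinite. By tensoring over $\La_n[K/K']$, we see that $\cE$ acts on $R\Ga(\Sh_K,W)$ for every finite smooth $\cO[K^{S_0}]$-module $W$. This action is functorial in $W$ and commutes with pullbacks and traces. Passing to limits, $\cE$ acts on completed cohomology and on $\mathbb H^i(\xi)=\varinjlim_KH^i(\Sh_K,\xi)$, commuting with $\mathbf G$. Elements of $\Ga_E$ and Hecke operators at $S_0$ are natural operators.

\subsection{}\label{ss:limit}
For a large prime $p$, we define \emph{natural operators away from $p$} in the same way, using only levels with component $G(\bZ_p)$ at $p$. Suppose that $\alpha_j$ is a natural operator away from $p_j$ and that $p_j\to\infty$. Each $C_n(K',K)$, and each compatibility in Definition \ref{ss:natural}, is covered by $\alpha_j$ for all large $j$. Hence a subsequence of the $\alpha_j$ converges to an element of $\cE$. On each $H^i(\Sh_K,\xi)$, this convergence is $\ell$-adic.

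\subsection{}\label{ss:local}
Let $p$ be a large prime, let $v$ be a place of $\overline\bQ$ above $p$, and let $\phi\in\Ga_\bQ$ be a Frobenius element at $v$. Consider the coset $\wh G\phi\subseteq\wh G\rtimes\Gal(L/\bQ)$ as a scheme over $\cO$. Write $\cK_v$ for the algebra of $\wh G$-equivariant morphisms $\wh G\phi\to\End(r_\mu)$. Such algebras were used in this context by Xiao--Zhu \cite{XZ17}.

\begin{prop*}
The algebra $\cK_v$ acts by natural operators away from $p$. Moreover,
\begin{enumerate}[\upshape a)]
\item invariant functions on $\wh G\phi$ act on $\mathbb H^i(\xi)^{G(\bZ_p)}$ through Satake parameters,
\item the morphism $y\mapsto p^{eN/2}r_\mu(y^e)$ acts as $\phi^e\in\Ga_E$.
\end{enumerate}
\end{prop*}
\begin{proof}
By \cite[Theorem I and \S1.4]{DHKZ}, the Igusa stack gives a sheaf $\cF$ on $\Bun_G$, functorial in $K^p$, such that
\begin{equation}\label{eq:igusa}\tag{$\star$}
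R\Ga(\Sh_{K^p},\La_n)\cong i_1^*T_\mu\cF[-N](-\tfrac N2)
\end{equation}
equivariantly for $G(\bQ_p)\times W_{E_v}$. Since $G$ is adjoint, the spectral action of \cite[Theorem X.0.1]{FS21} is defined over $\cO$ for every $\ell$. Under it, $T_\mu$ is the action of the vector bundle attached to $r_\mu$ on the stack of parameters, with its tautological $W_{E_v}$-action. Evaluation of parameters at $\phi$ maps $\cK_v$ to endomorphisms of this bundle, and hence to endomorphisms of the functor $T_\mu$. Taking $G(\bZ_p)$-invariants in \eqref{eq:igusa} gives the action and proves b). Invariant functions act through the Bernstein center. Part a) follows because the Fargues--Scholze parameter of a spherical representation is its Satake parameter \cite[Theorem IX.0.5]{FS21}.
\end{proof}

We also use the congruence relation \cite[\S1.4]{DHKZ}. If $f=[E_v:\bQ_p]$, then on the part of $\mathbb H^i(\xi)$ with Satake parameter $y$, the element $\phi^f$ is killed by the characteristic polynomial of $p^{fN/2}r_\mu(y^f)$. Here, as usual, $\Ga_E$ acts on $r_\mu$ fixing a highest weight vector.

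\section{Big representations}\label{s:big}
In this section, we recall the Galois representations attached to forms that are Steinberg above $\ell$, and we determine their contribution to cohomology. We then show that these forms detect endomorphisms of suitable Banach representations.

\subsection{}\label{ss:galois}
Write an irreducible algebraic representation of $G$ as $\xi=\boxtimes_\jmath\,\xi_\jmath$, where $\jmath$ runs over embeddings $F\to\Ql$. Let $\|\xi_\jmath\|$ be the length of the infinitesimal character of $\xi_\jmath$. Up to conjugacy, only finitely many proper connected reductive subgroups of $\wh H^{\ad}$ contain a regular unipotent element, and each has smaller rank \cite{SS97}. We call $\xi$ \emph{generic} if the $\|\xi_\jmath\|$ are distinct, each $\xi_\jmath$ has regular highest weight, and the infinitesimal character of each $\xi_\jmath$ lies in the Lie algebra of no such subgroup. In type $D$, we also require it to be regular in the standard representation. The conditions on a single $\xi_\jmath$ exclude a subset of a finite union of affine hyperplanes.

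\begin{defn*}
An automorphic representation $\pi$ of $G$ is \emph{big} if it contributes to $\mathbb H^N(\xi)$ for a generic $\xi$ and is Steinberg at every place above $\ell$. We put $V(\pi)=\Hom_{\mathbf G}(\pi_f^{S_0},\mathbb H^N(\xi))$.
\end{defn*}

There are countably many big representations, and all of them are spherical at $S_0$. Recall that the $C$-group of $G$ is $\wh G\rtimes(\mathbb G_m\times\Gal(L/\bQ))$.

\begin{prop*}
Let $\pi$ be big. Then there is a continuous homomorphism $\rho_\pi$ from $\Ga_\bQ$ to the $C$-group of $G$ with the following properties.
\begin{enumerate}[\upshape a)]
\item For almost all $v$, the element $y_\pi(\phi)\in\wh G\phi$ obtained from $\rho_\pi(\phi)$ by untwisting with $\sqrt p$ has the Satake parameter of $\pi$ as its semisimple part.
\item Every open subgroup of $\Ga_L$ has Zariski dense image in $\wh G^{\ad}$. At an embedding $\jmath_0:\overline\bQ\to\Ql$, the Hodge--Tate cocharacter in $\wh H_\tau^{\ad}$ has length $\|\xi_{\jmath_0\tau}\|$.
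\item If $\iota$ lies in an inertia group at a prime of $S_0$ and fixes $\tau$, then $\iota$ acts trivially on $\wh\fh_\tau$.
\item Suppose that $G$ splits at $q\neq\ell$ and that $\pi_q$ contains a character $\chi$ of an Iwahori subgroup, trivial on its pro-$q$ radical. Then the semisimplified image of inertia at $q$ in $\wh G^{\ad}$ is given by $\chi$ through class field theory. In type $D$, this holds up to the diagram involution on each factor.
\end{enumerate}
\end{prop*}
\begin{proof}
This collects known results. By Shapiro's lemma, we may work with $H$ and $\Ga_F$. Compare the trace formulas of $H$ and of its quasi-split form, with Lefschetz functions above $\ell$ and $\infty$, as in \cite{Lab99} and \cite[\S6]{KS23}. Since the weight is regular, all contributions have the same sign. At the other finite places where $H$ is quasi-split, the test functions are arbitrary and equal. So $\pi$ transfers to a representation $\pi^*$ of the quasi-split form that has weight $\xi$, is Steinberg above $\ell$, and agrees with $\pi$ at all of those places.

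Pull $\pi^*$ back to the corresponding classical group, and transfer a constituent to a general linear group by \cite{Art13,Mok15}, which are unconditional by \cite{AGIKMS,HD26}. The result is regular algebraic, polarized, cuspidal, and Steinberg above $\ell$. Its Galois representation satisfies local-global compatibility at every finite place, including those above $\ell$ \cite{Car12,Car14}. In types $A$ and $B$, this representation and its sign \cite{BC11} give $\rho_\pi$ satisfying a). In types $C$ and $D$, it lifts to $\rho_\pi$ satisfying a) by \cite[Theorem A]{KS23} and \cite[Theorem A]{KS24}. The latter applies because of (H).

Local-global compatibility gives c), d) and the Hodge--Tate cocharacters. It also shows that the Zariski closure of the image in $\wh H^{\ad}_\tau$, which is reductive, contains a regular unipotent element. As $\xi$ is generic, this closure is all of $\wh H^{\ad}_\tau$. The lengths $\|\xi_\jmath\|$ are distinct, so Goursat's lemma finishes the proof of b).
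\end{proof}

\subsection{}\label{ss:structure}
Through $\rho_\pi$, each $g\in\Ga_\bQ$ induces isomorphisms $\wh H_\tau\to\wh H_{g\tau}$ and compatible linear maps $r_x\to r_{gx}$. We normalize the latter so that $\phi$ acts as $p^{N_x/2}y_\pi(\phi)$, where $N_x$ is the dimension of the flag variety of $x$. Thus $\Ga^{[\mu]}$ acts on
\[
R(\pi)=\bigotimes_{x\in\Sigma}r_x,
\]
with $(g_\tau)$ sending the factor at $x=(\tau,\mu_\tau)$ to the factor at $g_\tau x$. The following argument is essentially Nekov\'a\v{r}'s \cite[\S3]{Nek18}.

\begin{lem*}
As a representation of $\Ga_E$, the space $V(\pi)$ is a direct sum of copies of the irreducible representation $R(\pi)$.
\end{lem*}
\begin{proof}
Write $V=V(\pi)$ and $R=R(\pi)$, and let $M$ be the Zariski closure of $\Ga_E$ in $\GL(V)\times\GL(R)$. By Proposition \ref{ss:galois}.b), the image of $M^\circ$ in $\GL(R)$ contains $r_\mu(\wh G)$ and equals it up to scalars. By the congruence relation and Chebotarev's theorem, every element of $M$ satisfies on $V$ its characteristic polynomial on $R$.

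It follows that the kernel $U$ of $M^\circ\to\GL(R)$ is unipotent, and that every weight of $V$ is a weight of $R$. Since $R$ is minuscule, all composition factors of $V$ under $M^\circ$ equal $R$. Hence the composition factors of $\mathrm{Lie}\,U$ occur in $\End(R)$, and each of them has a zero weight. If $U\neq1$, then a Cartan subgroup of $M^\circ$ is not a torus, so a generic element of $M^\circ$ is not semisimple. But a generic element has distinct eigenvalues on $R$, so it is semisimple. Thus $U=1$, and $V=R\otimes V_0$ for a representation $V_0$ of $\pi_0(M)$.

Each component of $M$ contains an element $g$ that preserves a fixed Borel pair of $\wh G$. Multiply $g$ by a generic value of the sum of the positive coroots, and compare the eigenvalues of highest degree on $V$ and on $R$. This shows that all eigenvalues of $g$ on $V_0$ equal $1$.
\end{proof}

The isomorphism $V(\pi)\cong R(\pi)\otimes V_0$ is unique up to $\GL(V_0)$, so $\Ga^{[\mu]}$ and $\wh\fg$ act canonically on $V(\pi)$. We call a family of endomorphisms of the $V(\pi)$, indexed by all big $\pi$, \emph{natural} if it is induced by an element of $\cE$.

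\subsection{}\label{ss:rank}
For $j\geq1$ and $\jmath:F\to\Ql$, choose pairwise distinct powers $n_{j,\jmath}$ of $4$. Let $\Xi_j$ be the set of generic $\xi$ with $\frac12n_{j,\jmath}\leq\|\xi_\jmath\|\leq n_{j,\jmath}$ for all $\jmath$. Put $W_j=\bigoplus_{\xi\in\Xi_j}\End(\xi)$, with $G(\bQ_\ell)$ acting by left multiplication. For large $j$, Weyl's dimension formula gives
\[
\dim W_j\gg\prod_\jmath n_{j,\jmath}^{\dim H}.
\]
The use of enveloping algebras in the next proof follows Ardakov--Wadsley \cite{AW13} and Fu \cite{Fu24}.

\begin{lem*}
Let $J$ be a compact open subgroup of $G(\bQ_\ell)$, let $\epsilon:J\to\{\pm1\}$ be a continuous character, and let $J_0\lhd J$ be a sufficiently small uniform open subgroup. Let $A$ be a matrix over $\cO[[J]][\frac1\ell]$, and let $r$ be its rank over $\cO[[J_0]]$. Then
\[
\lim_{j\to\infty}\frac{\mathrm{rank}(A\mid W_j\otimes\epsilon)}{\dim W_j}=\frac r{[J:J_0]}.
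\]
\end{lem*}
\begin{proof}
First, let $A=a$ be a nonzero element of $\cO[[J_0]]$. Choose a basis of nilpotent elements in each simple factor of $\mathrm{Lie}\,G\otimes\cO[\frac1\ell]$. Scale these elements $Y_i$ so that their $\cO$-span $\mathfrak l$ lies in a Chevalley lattice and satisfies $[\mathfrak l,\mathfrak l]\subseteq\ell\mathfrak l$. Let $\wh U$ be the $\ell$-adic completion of $U(\mathfrak l)$. If $\kappa$ is the residue field of $\cO$, then $\wh U\otimes\kappa$ is the polynomial ring $\kappa[Y_i]$.

For small $J_0$, the exponential gives a map $\cO[[J_0]]\to\wh U$ that is compatible with the actions on algebraic representations. It is injective because polynomials are dense among continuous functions on $J_0$. After scaling $a$, we may therefore assume that it has nonzero image $\bar a$ in $\kappa[Y_i]$.

The image $B_j$ of $\wh U$ in $W_j$ is a lattice. If $Y_i$ lies in the factor indexed by $\jmath$, then $Y_i^{m_i}=0$ on $W_j$ for some $m_i\asymp n_{j,\jmath}$. So the cokernel of $a$ on $W_j$ has dimension at most
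\[
\dim_\kappa(B_j/aB_j)\otimes\kappa\leq\dim_\kappa\kappa[Y_i]/(\bar a,Y_i^{m_i}).
\]
The last quotient is spanned by the monomials that are not divisible by any $Y_i^{m_i}$ or by the leading monomial of $\bar a$. There are $O(\prod_im_i/\min_im_i)=o(\dim W_j)$ of these. This proves the lemma for $a$.

In general, the limit of the left side along any ultrafilter is a Sylvester matrix rank function on $\cO[[J]]$. It takes the value $1$ on nonzero elements of $\cO[[J_0]]$, so it extends to the Ore localization at these elements. Because $G$ is adjoint, $J$ has no nontrivial finite normal subgroup. Thus $\cO[[J]]$ is prime by \cite[Theorem A]{AB07}, and the localization is simple Artinian. Such a ring has only one Sylvester matrix rank function, and the right side is one.
\end{proof}

\subsection{}\label{ss:density}
For an admissible smooth representation $\sigma$ of $G(\bQ_\ell)$, put $\mathrm{EP}(\sigma)=\sum_i(-1)^i\dim H^i(G(\bQ_\ell),\sigma)$.

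\begin{prop*}
Let $\Pi$ be an admissible unitary Banach representation of $G(\bQ_\ell)$ whose dual is projective over $\cO[[J_0]][\frac1\ell]$ for a compact open subgroup $J_0$. Let $\alpha\neq0$ be an equivariant endomorphism of $\Pi$, and let $\sigma_\xi$ be the image of $\alpha$ on the smooth vectors of $\Pi\otimes\xi$. Then for every large $j$, some $\xi\in\Xi_j$ satisfies $\mathrm{EP}(\sigma_\xi)\neq0$.
\end{prop*}
\begin{proof}
Let $f$ run over the orbits of facets in the building of $G(\bQ_\ell)$, with stabilizers $J_f$ and orientation characters $\epsilon_f$. By \cite[\S2]{Kot88},
\[
\mathrm{EP}(\sigma_\xi)=\sum_f(-1)^{\dim f}\dim(\sigma_\xi\otimes\epsilon_f)^{J_f}.
\]
The dual of $\Pi$ is projective over $\cO[[J_f]][\frac1\ell]$ by averaging. So $\alpha$ is given by a matrix over this ring, whose rank on $\xi\otimes\epsilon_f$ is $\dim(\sigma_\xi\otimes\epsilon_f)^{J_f}$. For small $J_0$, let $r$ be $\vol(J_0)$ times the rank of $\alpha$ over $\cO[[J_0]]$. This is independent of $J_0$, and it is positive because projective modules are torsion-free. Lemma \ref{ss:rank} gives
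\[
\lim_{j\to\infty}\frac1{\dim W_j}\sum_{\xi\in\Xi_j}\dim\xi\cdot\mathrm{EP}(\sigma_\xi)=r\sum_f\frac{(-1)^{\dim f}}{\vol(J_f)}.
\]
The last sum is nonzero, since the Euler--Poincar\'e measure of $G(\bQ_\ell)$ is nonzero \cite[\S3.4]{Ser71}.
\end{proof}

\section{A Hartogs principle}\label{s:hartogs}
We now pass from big representations to all of cohomology. A regular tame character at one auxiliary prime forces cohomology into the middle degree, where \S\ref{s:big} applies. With many auxiliary primes, the locus where every character is irregular has codimension greater than the length of the cohomology complex. We show that it can then be ignored.

\subsection{}\label{ss:TW}
A \emph{Taylor--Wiles prime} is a sufficiently large prime $q\equiv1\pmod\ell$ that splits completely in $L$, together with a place of $\overline\bQ$ above it. The group $G$ splits at $q$. Let $T$ be a split maximal torus, let $I$ be an Iwahori subgroup containing $T(\bZ_q)$, and let $I^+$ be its pro-$q$ radical.

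Write $\Delta_q$ for the maximal $\ell$-power quotient of $\bF_q^\times$. Viewing $\eta$ as a character of $T$, we get a homomorphism $I\to T(\bF_q)\to\Delta_q$. Let $t_q\in\Ga_L$ lift a generator of tame inertia at the chosen place, and write the corresponding generator of $\Delta_q$ as $1+s_q\in\cO[\Delta_q]$. Let $z$ be the order of the center of $\wh H$. Fix an integer $m_0>0$ that is divisible by $z\langle\lambda-\lambda',\eta\rangle$ for all distinct weights $\lambda,\lambda'$ of each $r_x$, and put
\[
\delta_q=(1+s_q)^{m_0}-1.
\]
For a finite set $Q$ of Taylor--Wiles primes at which $K$ is hyperspecial, put $\Delta_Q=\prod_{q\in Q}\Delta_q$, and let $K_0(Q)\subseteq K$ be the subgroup that is Iwahori at $Q$. Every $\cO[\Delta_Q]$-module gives a local system on $\Sh_{K_0(Q)}$.

A big $\pi$ has \emph{type} $\chi:\Delta_Q\to\Ql^\times$ if it contributes to $H^N(\Sh_{K_0(Q)},\chi\otimes\xi)$ for some $K$. We normalize class field theory so that Proposition \ref{ss:galois}.d) then sends $t_q$ to $\eta(\chi(1+s_q))$. An element of $\cE[\Delta_Q]$ acts on $V(\pi)$ after applying $\chi$.

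\subsection{}\label{ss:vanishing}
The next result is a version of the vanishing theorem of Caraiani--Scholze \cite{CS17} that is uniform in $q$. We follow Koshikawa's method \cite{Kos21}.

\begin{prop*}
There is an integer $c$, depending only on $(G,X)$ and $\eta$, with the following property. Let $q$ be a Taylor--Wiles prime, let $K=K^qG(\bZ_q)$ be a level, and let $W$ be a finite smooth $\cO[K^{S_0,q}\times\Delta_q]$-module. Then $\delta_q^c$ kills $H^i(\Sh_{K_0(q)},W)$ for all $i\neq N$.
\end{prop*}
\begin{proof}
Let $\sigma\in W_{\bQ_q}$ be a Frobenius element, and put $t=t_q$. For a leg $x$, define an invariant function of local parameters $\varphi$ by
\[
h_x(\varphi)=\det\big(\tr r_x\varphi(t^{i+j}\sigma)\big)_{0\leq i,j<\dim r_x}.
\]
If $r_x\varphi(t)$ is diagonal, then $h_x(\varphi)$ is its discriminant times the product of the diagonal entries of $r_x\varphi(\sigma)$. Let $h$ be the product of all the $h_x$ and the idempotent that cuts out tame parameters. It acts on sheaves on $\Bun_G$, commuting with Hecke operators. On the stratum $b$, it acts through the Fargues--Scholze parameters of $G_b$, up to an unramified twist \cite[Theorems IX.5.2 and IX.7.2]{FS21}.

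Let $b$ be a non-ordinary element of the Kottwitz set of $(G,X)$ at $q$. We claim that $h$ acts as zero on every smooth $\cO[G_b(\bQ_q)]$-module. It suffices to check this on irreducible representations over $\Ql$. Since $G$ is split adjoint and $\mu$ is minuscule, the factor $J$ of $G_b$ at some leg $x$ is not split.

Suppose that an irreducible representation of $J(\bQ_q)$ has a tame parameter $\varphi$ with $h_x(\varphi)\neq0$. Then $r_x\varphi(t)$ has distinct eigenvalues. The element $r_x\varphi(\sigma)$ permutes the eigenlines and has nonzero diagonal entries, so it is diagonal. Hence $r_x\varphi(t)^q=r_x\varphi(t)$. On the other hand, Cotner--Feng \cite[Theorem 1.1.1]{CF26} compute the restriction to inertia of the parameter of the supercuspidal support. As $\varphi$ is tame and $q$ is large, this support has depth zero. It arises from a character of an unramified maximal torus of $J$, say of type $u$ in the Weyl group. Their formula places $\varphi(t)$ in the dual torus, where it satisfies $u(\varphi(t))=\varphi(t)^q$. Therefore $u$ fixes every weight of $r_x$, so $u=1$ and $J$ is split. This contradiction proves the claim.

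The stalks of the sheaf $\cF$ in \eqref{eq:igusa} are stalks of $R\pi_{\mathrm{HT}*}\La_n$. The flag variety has a basis of opens whose preimages come from affinoids at finite level \cite[\S4.4]{BP21}. By Artin vanishing for affinoids \cite{BM21}, these stalks lie in degrees $[0,N]$. Thus $h^{N+1}$ kills $i_{b!}i_b^*\cF$ for non-ordinary $b$. The ordinary stratum of the flag variety is the profinite set of its $\bQ_q$-points, so it contributes to \eqref{eq:igusa} only in degrees at most $N$. The number of strata does not depend on $q$. Hence a fixed power of $h$ kills $H^i(\Sh_{K^q},\La_n)$ for $i>N$.

On $I^+$-invariants, $h$ acts as the product of the discriminants of the $r_x$, viewed in $\cO[T(\bF_q)]$. Indeed, this may be checked on principal series in characteristic zero, where it follows from $\det r_x=1$. The image of this product in $\cO[\Delta_q]$ divides a fixed power of $\delta_q$. Now shrink $K^q$ so that it acts trivially on $W$, and apply the spectral sequence for the derived tensor product with $W$. In degrees above $N$, it involves only cohomology in degrees above $N$. This proves the proposition for $i>N$, and Poincar\'e duality gives the case $i<N$.
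\end{proof}

\subsection{}\label{ss:koszul}
Put $k=2N+2$ and $A_D=\La_n[s_1,\dotsc,s_k]/(s_1^D,\dotsc,s_k^D)$.

\begin{lem*}
Let $a\geq1$, $b=ka$ and $D>b$. Let $\cH$ be a bounded complex of free $A_D$-modules in degrees $\geq-2N$, and suppose that every $s_i^a$ kills $H^{<0}(\cH)$. Put $\cH'=\cH\otimes_{A_D}A_{D-b}$.
\begin{enumerate}[\upshape a)]
\item If $\alpha\in H^0(\cH)$ is killed by every $s_i^a$, then $\alpha$ maps to zero in $H^0(\cH')$.
\item If $\beta_1,\dotsc,\beta_k\in H^0(\cH)$ satisfy $s_j^a\beta_i=s_i^a\beta_j$, then there is $\beta\in H^0(\cH')$ with $s_i^b\beta=s_i^{b-a}\beta_i$ for all $i$.
\end{enumerate}
\end{lem*}
\begin{proof}
Let $\Kos_m$ be the Koszul complex of $s_1^m,\dotsc,s_k^m$ over $\La_n[s_1,\dotsc,s_k]$, placed in degrees $[0,k]$. The transition map $\Kos_m\to\Kos_{m+a}$ is multiplication by $\prod_{i\in J}s_i^a$ on the summand indexed by $J\subseteq\{1,\dotsc,k\}$. In the spectral sequence
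\[
E_1^{p,j}=\Kos_m^p\otimes H^j(\cH)\Longrightarrow H^{p+j}(\cH\otimes\Kos_m),
\]
it therefore vanishes on the terms with $p>0$ and $j<0$.

For $m=a$, the class $\alpha$ lies in $E_2^{0,0}$. Each transition kills its next higher differential. After $k-1$ transitions, we find that $\alpha$ lifts to $H^0(\cH\otimes\Kos_b)$. Similarly, $(s_i^{b-a}\beta_i)_i$ lifts to $H^1(\cH\otimes\Kos_b^{\geq1})$.

Next, the map $A_D\otimes\Kos_b\to A_{D-b}\otimes\Kos_b$ factors through
\[
\bigotimes_{i=1}^k\Big[\La_n[s_i]/s_i^{D-b}\xrightarrow{\ s_i^b\ }\La_n[s_i]/s_i^D\Big]\simeq A_b[-k].
\]
Since $\cH\otimes A_b[-k]$ lies in degrees $\geq2$, the map $\cH\otimes\Kos_b\to\cH'\otimes\Kos_b$ is zero on $H^0$ and $H^1$. This proves a). Part b) follows from the exact sequence
\[
H^0(\cH')\to H^1(\cH'\otimes\Kos_b^{\geq1})\to H^1(\cH'\otimes\Kos_b).\qedhere
\]
\end{proof}

\subsection{}\label{ss:key}
Fix levels $K'\lhd K$ and integers $n$ and $D$. Choose Taylor--Wiles primes $Q=\{q_1,\dotsc,q_k\}$ at which $K'$ is hyperspecial. We take them so close to $1$ in $\bZ_\ell$ that $q_i\equiv1\pmod{\ell^n}$ and that $s_{q_i}\mapsto s_i$ makes $A_D$ a quotient of $\cO[\Delta_Q]$. Write $\delta_i=\delta_{q_i}$, and put
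\[
C_Q=R\Ga(\Sh_{K'_0(Q)},A_D)\in D(A_D[K/K']).
\]
Its endomorphism complex $\cH$ consists of free $A_D$-modules in degrees $[-2N,2N]$. We have a homomorphism $\cE[\Delta_Q]\to H^0(\cH)$.

We call a set of big representations \emph{dense} if, for infinitely many $j$, it contains all big representations with weight in $\Xi_j$.

\begin{lem*}
There is an integer $c$, depending only on $(G,X)$ and $\eta$, such that for every $i$,
\begin{enumerate}[\upshape a)]
\item $\delta_i^c$ kills $H^{<0}(\cH)$,
\item if $\alpha\in\cE[\Delta_Q]$ kills $V(\pi)$ for all $\pi$ in a dense set and all types of $\pi$, then $\delta_i^c\alpha=0$ in $H^0(\cH)$.
\end{enumerate}
\end{lem*}
\begin{proof}
Call a module \emph{negligible} if it is killed by a power of $\delta_i$ depending only on $(G,X)$ and $\eta$. By Proposition \ref{ss:vanishing}, the group $H^j(C_Q)$ is negligible for $j\neq N$. The group $H^m(\cH)$ is built from a bounded number of subquotients of the $\Ext^p(H^j(C_Q),H^{j+m-p}(C_Q))$. For $m\leq0$, all of these are negligible except $\End H^N(C_Q)$ in degree $0$. This proves a), and it reduces b) to showing that $\alpha H^N(C_Q)$ is negligible.

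Let $\chi$ be a character of $\Delta_Q$ with $\chi(\delta_i)\neq0$. Consider the completed homology complex at $\ell$ with coefficients in $\chi$, at any tame level that is Iwahori at $Q$. It is a perfect complex over an Iwasawa algebra. By Proposition \ref{ss:vanishing} and passage to the limit, a fixed nonzero scalar kills the homology outside degree $N$ of its tensor product with any finitely generated module. So after inverting $\ell$, it is a projective module in degree $N$. Let $\Pi_\chi$ be the dual Banach representation. The smooth vectors of $\Pi_\chi\otimes\xi$ form the classical cohomology with coefficients in $\chi\otimes\xi$.

Suppose that $\alpha\neq0$ on $\Pi_\chi$. By Proposition \ref{ss:density}, for every large $j$ it is nonzero on the contribution of some $\pi$ with weight in $\Xi_j$ and $\mathrm{EP}(\pi_\ell)\neq0$. As $\pi$ is unitary, Casselman's theorem \cite[\S2]{Kot88} shows that each of its components above $\ell$ is Steinberg or trivial. A trivial component at an isotropic place would make $\pi$ one-dimensional, which is impossible in this weight. So $\pi$ is big, contrary to our hypothesis. Thus $\alpha=0$ on $\Pi_\chi$.

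It follows that $\delta_i\alpha$ maps $H^N(\Sh_{K'_0(Q)},\cO[\Delta_Q])$ into its torsion submodule. This torsion comes from $H^{N-1}$ with finite coefficients, so it is negligible. The cokernel of the map to $H^N(C_Q)$ embeds in a group $H^{N+1}$, so it is negligible as well. Hence $\alpha H^N(C_Q)$ is negligible.
\end{proof}

\subsection{}\label{ss:faithful}
Let $w$ be the $k$-th power of the order of the Weyl group of $G$. Reduction modulo $(s_1,\dotsc,s_k)$ turns $C_Q$ into $C_n(K_0'(Q),K_0(Q))$. The composite of pullback from $C_n(K',K)$ and the trace is multiplication by $[K:K_0(Q)]\equiv w\pmod{\ell^n}$. Note also that $\delta_i$ divides a power of $s_i$ in $\La_n[[s_i]]$, and that this power does not depend on $D$ or $Q$. We can now prove a sharper form of Theorem C.

\begin{thm*}
If $\alpha\in\cE$ kills $V(\pi)$ for all $\pi$ in a dense set, then $w\alpha=0$.
\end{thm*}
\begin{proof}
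Fix $K'\lhd K$ and $n$. Choose $a$ so that $\delta_i^c$ divides $s_i^a$, then choose $D>ka$, and then choose $Q$. By Lemma \ref{ss:key} and Lemma \ref{ss:koszul}.a), the operator $\alpha$ vanishes on $C_n(K'_0(Q),K_0(Q))$. Composing with pullback and trace shows that $w\alpha$ vanishes on $C_n(K',K)$.
\end{proof}

\subsection{}\label{ss:extension}
The second half of Lemma \ref{ss:koszul} removes denominators.

\begin{prop*}
Let $\theta$ be a family of endomorphisms of the $V(\pi)$, and let $c'\geq1$. Suppose that, for every Taylor--Wiles prime $q$, some $\theta_q\in\cE[\Delta_q]$ acts on $V(\pi)$ as $\chi(\delta_q)^{c'}\theta$ whenever $\pi$ has type $\chi$. Then there is $\beta\in\cE$ with the following property. If $f_j,f_j',f\in\cE$ satisfy $\sum_jf_j\theta f'_j=f$ on every $V(\pi)$, then $\sum_jf_j\beta f'_j=wf$.
\end{prop*}
\begin{proof}
By compactness, it suffices to construct $\beta$ on finitely many $C_n(K',K)$, subject to finitely many of the compatibilities in Definition \ref{ss:natural} and to the stated relations. Let $n$ be the largest integer that occurs. Write $s_i^a=u_i\delta_i^{c+c'}$ in $\La_n[[s_i]]$, put $b=ka$, and take $D>(k+1)b$. Choose one set $Q$ as in \ref{ss:key} that avoids all of our finitely many data.

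Put $\beta_i=u_i\delta_i^c\theta_{q_i}\in H^0(\cH)$. The element $\delta_j^{c'}\theta_{q_i}-\delta_i^{c'}\theta_{q_j}$ satisfies the hypothesis of Lemma \ref{ss:key}.b). Hence $s_j^a\beta_i=s_i^a\beta_j$. Lemma \ref{ss:koszul}.b) now gives an endomorphism $\beta'$ of $C_Q\otimes A_{D-b}$ with $s_i^b\beta'=s_i^{b-a}\beta_i$.

Each required compatibility holds for $\beta'$ after multiplication by any $s_i^b$, because it holds for $\beta_i$. The same is true of each relation $\sum_jf_j\beta'f_j'=f$, since
\[
s_i^b\Big(\sum_jf_j\beta'f'_j-f\Big)=s_i^{b-a}u_i\delta_i^c\Big(\sum_jf_j\theta_{q_i}f'_j-\delta_i^{c'}f\Big)=0
\]
by Lemma \ref{ss:key}.b). Apply Lemma \ref{ss:koszul}.a) with $(b,D-b)$ in place of $(a,D)$. It shows that all of these identities hold exactly modulo $(s_1,\dotsc,s_k)$. Composing the reduction of $\beta'$ with pullback and trace gives $\beta$.
\end{proof}

\section{Limits of local operators}\label{s:limits}
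In this section, we compare the operators of \ref{ss:local} with the tensor structure of $V(\pi)$. At a single prime, the comparison holds only up to conjugation. This is enough to construct the elements of $\Ga^{[\mu]}$ that move no leg. We then use inertia to construct an operator that mixes linked legs.

\subsection{}\label{ss:gauge}
Let $\pi$ be big, and let $\gamma\in\Ga_\bQ$. Through $\rho_\pi$, the element $\gamma$ acts on $\wh G$, and we write $Z$ for its group of fixed points. We say that $\gamma$ is \emph{generic for $\pi$} if
\begin{enumerate}[i)]
\item the image of $\gamma^e$ in $\wh G^{\ad}$ is the image of a regular semisimple element of $\wh G$, so that $Z$ is a torus,
\item $\gamma^e$ acts by distinct scalars on the distinct $Z$-weight spaces of $R(\pi)$.
\end{enumerate}
These are Zariski open conditions on each coset of $\wh G^{\ad}$. They hold for a generic element that preserves a Borel pair. Indeed, a pinned automorphism of the simply connected group $\wh G$ has a connected fixed torus, and this torus contains regular elements. By Proposition \ref{ss:galois}.b), the elements that are generic for $\pi$ form a dense open subset of $\Ga_\bQ$.

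Let $\phi$ be a Frobenius element at a large place $v$. The algebra $\cK_v$ acts on $V(\pi)$ in two ways. The \emph{geometric} action comes from Proposition \ref{ss:local}. The \emph{expected} action is evaluation at $y_\pi(\phi)$, acting on the factor $R(\pi)$.

\begin{lem*}
If $\phi$ is generic for $\pi$, then both actions factor through the evaluation map $\cK_v\to\End_Z(R(\pi))$. The resulting representations of $\End_Z(R(\pi))$ are isomorphic, and they are equal on its center.
\end{lem*}
\begin{proof}
The element $y=y_\pi(\phi)$ is semisimple. Its stabilizer $Z$ acts trivially on the normal space $\mathrm{Lie}\,Z$ to its orbit. By Luna's slice theorem, this orbit is a scheme-theoretic fiber of $\wh G\phi\to\wh G\phi/\!/\wh G$. Hence the fiber of $\cK_v\otimes\Ql$ at the Satake parameter is $\End_Z(R(\pi))$, and Proposition \ref{ss:local}.a) gives the first claim.

This algebra is a product of matrix algebras, and its center is generated by $r_\mu(y^e)$. Both actions send $p^{eN/2}r_\mu(y^e)$ to $\phi^e$. So they agree on the center, and therefore they are isomorphic.
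\end{proof}

\subsection{}\label{ss:partial}
For an automorphism $g$ of a semisimple Lie algebra in characteristic zero, define an element $\pr(g)$ of the Lie algebra by
\[
\tr(\ad\pr(g)\circ\ad Y)=\tr(g\circ\ad Y)\quad\text{for all }Y.
\]
This construction commutes with extension of scalars and with $g$-equivariant projections to factors. It defines an equivariant morphism $\pr:\wh G^{\ad}\to\wh\fg$ over $\bQ$, whose derivative at $1$ is the identity. We use it as a bounded substitute for the logarithm. For $g\in\Ga_L$, we get an element $\pr(g)\in\wh\fg$ that depends on $\pi$ and acts on $V(\pi)$.

\begin{prop*}\hfill
\begin{enumerate}[\upshape a)]
\item For every leg $x$ and every $g\in\Ga_x$, the family $g_x$ is natural.
\item For every $g\in\Ga_L$, a nonzero integer multiple of the family $\pr(g)$ is natural.
\end{enumerate}
\end{prop*}
\begin{proof}
Enumerate the big representations. By Chebotarev's theorem, there are Frobenius elements $\phi_j\in g\Ga_L$, at places $v_j$ above primes $p_j\to\infty$, such that $\phi_j$ is generic for the first $j$ representations and $\rho_\pi(\phi_j)\to\rho_\pi(g)$ for every $\pi$.

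For a), write $x=(\tau,\mu_\tau)$. By (H), the pinned action of $\phi_j$ on $\wh H_\tau$ is trivial. So $y\mapsto p_j^{N_x/2}r_x(y_\tau)\otimes1$ is an element of $\cK_{v_j}$. The torus $Z$ contains a maximal torus of $\wh H_\tau$, and $r_x$ has one-dimensional weight spaces. Hence this element is central in $\End_Z(R(\pi))$. By Lemma \ref{ss:gauge}, its geometric action on $V(\pi)$ is $(\phi_j)_x$ for large $j$. Now take a limit as in \ref{ss:limit}.

For b), the primes $p_j$ split completely in $L$, and $\End_Z(R(\pi))$ is commutative. Argue in the same way with an integral multiple of $y\mapsto dr_\mu(\pr(y))$.
\end{proof}

\subsection{}\label{ss:independent}
We call two sets of big representations \emph{independent} if no length $\|\xi_\jmath\|$ occurs in both. For example, the big representations with weight in $\bigcup_j\Xi_{2j}$ and those with weight in $\bigcup_j\Xi_{2j+1}$ form two independent dense sets.

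For a finite set $\cS$ of big representations, let $\fg_\cS\subseteq\bigoplus_{\pi\in\cS}\wh\fg$ be the $\bQ_\ell$-Lie algebra of the image of $\Ga_L$ in $\prod_{\pi\in\cS}\wh G^{\ad}$.

\begin{lem*}
Let $\cS_0$ and $\cS_1$ be independent finite sets, and let $g_0,g_1\in\Ga_L$. Then the element that equals $\pr(g_0)$ on $\cS_0$ and $\pr(g_1)$ on $\cS_1$ lies in $\fg_{\cS_0\cup\cS_1}$.
\end{lem*}
\begin{proof}
For any finite $\cS$, the algebra $\fg_\cS\otimes_{\bQ_\ell}\Ql$ embeds in a finite sum of $\Gal(\Ql/\bQ_\ell)$-conjugates of the representations $\wh\fh_\tau$ attached to $\pi\in\cS$. It surjects onto each summand by Proposition \ref{ss:galois}.b). So $\fg_\cS$ is semisimple, and its simple factors over $\Ql$ are among these summands. Applying $\pr$ to the action of $g\in\Ga_L$ on $\fg_\cS$ shows that $(\pr(g))_{\pi\in\cS}$ lies in $\fg_\cS$.

The Hodge--Tate weights of a simple factor at a fixed embedding determine one of the lengths $\|\xi_\jmath\|$. Hence $\fg_{\cS_0}$ and $\fg_{\cS_1}$ have no common simple quotient as representations of an open subgroup of $\Ga_L$. Goursat's lemma gives $\fg_{\cS_0\cup\cS_1}=\fg_{\cS_0}\oplus\fg_{\cS_1}$.
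\end{proof}

\subsection{}\label{ss:cartan}
Let $\iota$ lie in an inertia group at a prime of $S_0$, and let $\pi$ be big. By Proposition \ref{ss:galois}.c), the element $\iota^e$ acts trivially on $\wh\fg$. Moreover, the fixed algebra $\fd=\wh\fg^{\iota}$ is a sum of diagonally embedded copies of $\wh\fh$, one for each cycle of $\iota$ on $\Hom(F,\overline\bQ)$.

The \emph{Cartan component} of $R(\pi)$ is the irreducible $\fd$-submodule generated by the tensor product of highest weight vectors of the $r_x$. It occurs with multiplicity one. Write $\bp$ for the $\fd$-equivariant projector onto it, as well as for the induced projector on $V(\pi)$. Let $c_0>0$ be an integer that clears the denominators of this projector in the standard model of $r_\mu$ over $\bZ$. The following is the main step of the paper.

\begin{thm*}
The family $c_0\bp$ is natural.
\end{thm*}
\begin{proof}
For $g\in\Ga_L$, put $Y(g)=\sum_{i=0}^{e-1}\pr(\iota^ig\iota^{-i})\in\fd$. This factors through a dominant morphism $\wh G^{\ad}\to\fd$. By Baire's theorem, we can choose $g_0,g_1\in\Ga_L$ so that, for every big $\pi$,
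\begin{itemize}
\item $Y_0=Y(g_0)$ and $Y_1=Y(g_1)$ generate $\fd$,
\item each $Y_i$ is regular semisimple in $\fd$ and separates the weights of $\fd$ on $R(\pi)$.
\end{itemize}
By Proposition \ref{ss:partial}.b), nonzero multiples of $Y_0$ and $Y_1$ are natural.

Let $\mathcal B_0$ and $\mathcal B_1$ be independent dense sets. For $\pi\in\mathcal B_i$, put $Y=Y_i$. Fix a finite subset $\cS$ of $\mathcal B_0\cup\mathcal B_1$. By Lemma \ref{ss:independent}, we have $Y\in\fg_\cS$. So for large $m$, there is $g\in\Ga_L$ with image $\exp(\ell^mY)$ in $\wh G^{\ad}$ for every $\pi\in\cS$. Put $\gamma=\iota g$. Since $\iota$ fixes $Y$ and $\iota^e$ acts trivially,
\[
\gamma^e=\exp(e\ell^mY)\quad\text{in }\wh G^{\ad}.
\]
For large $m$, the element $\gamma$ is therefore generic for every $\pi\in\cS$, and its torus $Z$ is the maximal torus of $\wh G^\iota$ whose Lie algebra contains $Y$.

We now apply fusion. Let $\phi\in\iota\Ga_L$ be a Frobenius element at a large place $v$, and choose a base point $\tau$ in each cycle. For $y\in\wh G\phi$, identify the factors of $\wh G$ along a cycle of length $f$ with $\wh H_\tau$ by means of $1,y,\dotsc,y^{f-1}$. This defines a diagonal subgroup of $\wh G$, and hence a Cartan projector $\bp(y)$ on $r_\mu$. The diagonal subgroup is conjugate to the standard one by an element of $\wh G$ that depends algebraically on $y$ over $\cO$. Thus $y\mapsto c_0\bp(y)$ lies in $\cK_v$. Write $c_0\bp_v$ for its geometric action.

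Suppose that $\phi$ is generic for $\pi$. The centralizer of $y_\pi(\phi)$ is a maximal torus of the corresponding diagonal subgroup. Its extreme weight spaces in $R(\pi)$ are lines inside the Cartan component. By Lemma \ref{ss:gauge}, the operator $\bp_v$ on $V(\pi)$ is an idempotent of the same rank as $\bp$. It commutes with $\phi^e$, and it is the identity on the eigenspaces of $\phi^e$ that belong to extreme weights.

Let $\phi$ tend to $\gamma$ in the representations $\rho_\pi$ with $\pi\in\cS$, and take a limit as in \ref{ss:limit}. Then let $\cS$ exhaust $\mathcal B_0\cup\mathcal B_1$, and take another limit in $\cE$. We obtain $c_0\bp_\infty\in\cE$ such that, for every $\pi\in\mathcal B_i$, the operator $\bp_\infty$ on $V(\pi)$
\begin{enumerate}[i)]
\item is an idempotent of the same rank as $\bp$,
\item commutes with $Y_i$,
\item is the identity on the extreme weight spaces of $Y_i$.
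\end{enumerate}
A nonzero multiple of $[\bp_\infty,Y_i]$ comes from $\cE$, and it vanishes on the dense set $\mathcal B_i$. By Theorem \ref{ss:faithful}, it vanishes on every $V(\pi)$. Hence $\bp_\infty$ commutes with both $Y_0$ and $Y_1$, and so with $\fd$. For $\pi\in\mathcal B_0\cup\mathcal B_1$, property iii) shows that the image of $\bp_\infty$ contains the image of $\bp$, and i) shows that they are equal. As this image is an isotypic component, $\bp_\infty=\bp$.

Finally, let $\pi$ be any big representation. Remove from $\mathcal B_1$ the representations that share a length with $\pi$, and add $\pi$ to $\mathcal B_0$. The new sets are still independent and dense. The operator that they produce agrees with $\bp_\infty$ on $\mathcal B_0$, and therefore on $V(\pi)$ by Theorem \ref{ss:faithful}. So $\bp_\infty=\bp$ on $V(\pi)$ as well.
\end{proof}

\section{The plectic conjecture}\label{s:proof}
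It remains to recover transpositions from the Cartan projector. We do this using inertia at Taylor--Wiles primes, and then we deduce Theorem B and Theorem A.

\subsection{}\label{ss:swap}
Let $x$ and $x'=\iota x$ be distinct linked legs. The prime at which $\iota$ lies ramifies in $F$, so it belongs to $S_0$. Let $P\in\Ga^{[\mu]}$ be the transposition with entry $\iota$ at $x$, entry $\iota^{-1}$ at $x'$, and entry $1$ elsewhere.

\begin{prop*}
There is an integer $c_1>0$, bounded in terms of $\dim G$, such that the family $wc_1P$ is natural.
\end{prop*}
\begin{proof}
The operator $P$ on $R(\pi)$ commutes with $\fd$ and fixes the tensor product of highest weight vectors. Hence $P\bp=\bp$.

A Cartan subalgebra of $\fd$ decomposes each $r_y$ into weight lines. So it decomposes $R(\pi)$ into lines indexed by tuples $\lambda=(\lambda_y)_{y\in\Sigma}$ of weights. Let $e_\lambda$ be the corresponding projectors, and let $P\lambda$ be the tuple with $\lambda_x$ and $\lambda_{x'}$ exchanged. We have $e_\lambda\bp e_\lambda=c_\lambda e_\lambda$ for a rational number $c_\lambda$ that does not depend on $\pi$. For an invariant Hermitian form, $c_\lambda$ is the squared length of the Cartan projection of a unit pure tensor. This projection is given by multiplying nonzero sections of line bundles on a flag variety, so $c_\lambda>0$. Now
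\[
e_{P\lambda}\bp e_\lambda=Pe_\lambda P\bp e_\lambda=Pe_\lambda\bp e_\lambda=c_\lambda Pe_\lambda,
\]
and therefore
\begin{equation}\label{eq:swap}\tag{$\dagger$}
P=\sum_\lambda c_\lambda^{-1}e_{P\lambda}\,\bp\,e_\lambda.
\end{equation}
Let $c_1$ be the least positive integer such that every $c_1/(c_0c_\lambda)$ is an integer.

Let $q$ be a Taylor--Wiles prime. Choose a base point $\tau$ in each cycle of $\iota$. For a leg $y$ above $\iota^i\tau$, consider the element $(\iota^it_q^z\iota^{-i})_y$ of $\Ga^{[\mu]}$. By Proposition \ref{ss:partial}.a), it is induced by some $t_y\in\cE$.

Suppose that $\pi$ has type $\chi$ and that $\chi(\delta_q)\neq0$. By Proposition \ref{ss:galois}.d), the operator $t_y$ has the distinct eigenvalues $\chi(1+s_q)^{z\langle\nu,\eta_\tau\rangle}$ on $r_y$. Here $\nu$ runs over the weights of $r_y$, transported to $\tau$ by $\iota^{-i}$. Within a cycle, the $t_y$ are transports of a single element of $\wh H_\tau$. So their eigenlines are the weight lines for one Cartan subalgebra of $\fd$. The ambiguity in type $D$ is harmless. In the half-spin case it fixes $\eta_\tau$. In the standard case it relabels the weights in a cycle by an automorphism that preserves the $c_\lambda$.

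Put $u=(1+s_q)^z$, and define
\[
\widetilde e_\lambda=\delta_q\prod_{y\in\Sigma}\prod_{\nu\neq\lambda_y}\frac{\delta_q}{u^{\langle\lambda_y,\eta_\tau\rangle}-u^{\langle\nu,\eta_\tau\rangle}}\big(t_y-u^{\langle\nu,\eta_\tau\rangle}\big)\in\cE[\Delta_q].
\]
Each fraction is a Laurent polynomial in $1+s_q$, by the choice of $m_0$. For an integer $c_2$ independent of $q$, the element $\widetilde e_\lambda$ acts as $\chi(\delta_q)^{c_2}e_\lambda$ if $\chi(\delta_q)\neq0$, and as zero otherwise. Use Theorem \ref{ss:cartan} to lift $c_0\bp$ to $\cE$. By \eqref{eq:swap}, the element
\[
\theta_q=\sum_\lambda\frac{c_1}{c_0c_\lambda}\,\widetilde e_{P\lambda}\,(c_0\bp)\,\widetilde e_\lambda\in\cE[\Delta_q]
\]
acts as $\chi(\delta_q)^{2c_2}c_1P$ for every type $\chi$.

Apply Proposition \ref{ss:extension} to $\theta=c_1P$. We obtain $\beta\in\cE$ that satisfies $\beta\bp=wc_1\bp$ and $\beta g_y=(Pg_yP^{-1})\beta$ on every $V(\pi)$, for all legs $y$ and all $g\in\Ga_y$. The group $\prod_y\Ga_y$ acts irreducibly on $R(\pi)$. So the second relation shows that $P^{-1}\beta$ acts only on the multiplicity space, and the first shows that it equals $wc_1$.
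\end{proof}

\subsection{}\label{ss:proofB}
We now prove Theorem B.
\begin{proof}
Let $\overline\cE$ be the quotient of $\cE$ by its $w$-torsion. By Theorem \ref{ss:faithful}, it embeds in $\prod_\pi\End V(\pi)$. As $\overline\cE$ is compact, this embedding is a homeomorphism onto its image.

The kernel of the action of $\Ga^{[\mu]}$ on $\Sigma$ is the product of $\prod_x\Ga_x$ and the group of elements supported at the places with $\mu_\tau=1$. The second factor acts trivially on every $V(\pi)$. So by Proposition \ref{ss:partial}.a), this kernel acts through $\overline\cE$. It has finitely many cosets in $\Ga^\flat$, each represented by a word in $\Ga_E$ and the transpositions of Proposition \ref{ss:swap}. Hence there is an integer $c_3>0$ such that $c_3\gamma$ lies in $\overline\cE$ for every $\gamma\in\Ga^\flat$. The prime factors of $c_3$ are bounded in terms of $\dim G$.

We obtain a homomorphism $\Ga^\flat\to\overline\cE[\frac1\ell]^\times$. The map $\gamma\mapsto c_3\gamma$ is continuous, because it is continuous on each $V(\pi)$. The homomorphism extends the action of $\Ga_E$ and commutes with Hecke operators at $S_0$, since both statements hold on each $V(\pi)$. By Theorem \ref{ss:faithful}, it is determined by its effect on the $V(\pi)$, so it does not depend on any of our choices.

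The ring $\overline\cE[\frac1\ell]$ acts on every $\mathbb H^i(\xi)$, commuting with $\mathbf G$. Taking invariants gives the action at any level, neat or not. If $\ell\nmid wc_3$, then we have a continuous homomorphism $\Ga^\flat\to\cE^\times$, and \ref{ss:natural} gives the actions on integral, torsion and completed cohomology.

Finally, the canonical bundle of $\Sh_K$ is ample for neat $K$. By hard Lefschetz and \cite{Del94}, it determines a canonical isomorphism
\[
R\Ga(\Sh_K,\xi)\cong\bigoplus_iH^i(\Sh_K,\xi)[-i]
\]
in $D^b(\Ga_E,\Ql)$, compatible with Hecke correspondences. The right side lifts to $D^b(\Ga^\flat,\Ql)$ by what we have proved.
\end{proof}

\subsection{}\label{ss:proofA}
We conclude by proving Theorem A.
\begin{proof}
It suffices to show that $\Ga^\flat=\Ga^{[\mu]}$. The image of $\Ga^{[\mu]}$ in the permutations of $\Sigma$ consists of those permutations that keep each leg in its $\Ga_\bQ$-orbit. As $F'=F$, each such orbit maps bijectively to $\Hom(F,\overline\bQ)$. In case d), the group $\Ga_E$ already surjects onto this image.

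In the other cases, consider the graph on $\Hom(F,\overline\bQ)$ that joins $\tau$ to $\iota\tau$ whenever $\iota$ lies in an inertia group at a prime outside $S$. This graph is invariant under $\Ga_\bQ$. It is enough to show that the legs in each orbit span a connected subgraph. In case a), one inertia group is transitive, so the graph is complete. In case b), the graph has an edge, so it is complete by $2$-transitivity.

In case c), the graph is connected, because the Galois group of the Galois closure of $F$ is generated by inertia. Every finite connected graph has a vertex whose removal leaves it connected, and by transitivity every vertex of our graph has this property. So any $d-1$ vertices span a connected subgraph.
\end{proof}

\end{document}
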